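\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\la{\lambda}
\def\al{\alpha}
\def\ga{\gamma}
\def\ep{\epsilon}
\def\ze{\zeta}
\def\Om{\Omega}
\def\p{\partial}
\def\ol{\overline}
\def\ul{\underline}
\def\Sym{\operatorname{Sym}}
\def\GD{\operatorname{GD}}
\def\tr{\operatorname{tr}}
\def\im{\operatorname{Im}}

\title[The Dirichlet problem for hyperbolic polynomials]{The Dirichlet problem for hyperbolic polynomials with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyperbolic polynomial of degree $d$ in the $2$-jet of a function, whose roots are nondecreasing in the Hessian, defines $d$ fully nonlinear degenerate elliptic equations, one for each root. We prove the comparison principle for all of them, on any manifold, provided that the coefficients are of class $C^{2d-1,1}$. No convexity, symmetry, uniform ellipticity, or condition on the multiplicities is required. As a consequence, the Dirichlet problem is uniquely solvable on domains that are strictly convex for the polynomial. For regular data, the solution is H\"older continuous and so is its dependence on the coefficients. For every $d$, comparison fails for coefficients of class $C^{2d-1,\ga}$, $\ga<1$. The proofs rest on a new estimate for the roots, which strengthens Bronshtein's theorem and reduces to Oleinik's inequality in degree one.
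\end{abstract}

\maketitle

\section{Introduction}

The study of the roots of hyperbolic (that is, monic and real-rooted) polynomials as functions of parameters owes much to partial differential equations. Bronshtein \cite{Br79} showed that smooth coefficients give locally Lipschitz roots. This enabled him to solve the Cauchy problem, in Gevrey classes, for hyperbolic operators with variable coefficients and arbitrary multiplicities \cite{Br80}. Wakabayashi \cite{Wa} found a proof of the Lipschitz estimate by complex analysis. Parusi\'nski and Rainer obtained uniform bounds for $C^{d-1,1}$ coefficients, where $d$ is the degree \cite{PR15}. More recently they proved that the roots depend continuously on the coefficients in Sobolev norms \cite{PR24}.

Hyperbolic polynomials also govern a large class of \emph{elliptic} equations. It contains the real and complex Monge--Amp\`ere and Hessian equations, and it was developed by Caffarelli, Nirenberg, and Spruck \cite{CNS}, by Krylov \cite{Kr}, and by Harvey and Lawson \cite{HL09,HL}. Each root of a suitable hyperbolic polynomial in $D^2u$ defines an equation, called a \emph{branch}. For constant coefficients, the Dirichlet problem is well posed for all branches; see \cite{HL} and the monograph \cite{CHLP}.

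For variable coefficients, the general theories need further structure. Harvey and Lawson \cite{HL11,HL19} require that the equation can be locally reduced to constant coefficients by an affine change of the jet variables. Cirant, Payne, and Redaelli \cite{CP,CPR} require that the constraint sets vary continuously in the Hausdorff distance, which excludes even linear equations with a variable principal part. The structure condition of Crandall, Ishii, and Lions \cite[(3.14)]{CIL} and its refinement by Brustad \cite{Bru} do allow a variable principal part, but they have to be verified. For linear equations this is done with the Lipschitz square root of Freidlin \cite{Fr} and Phillips and Sarason \cite{PS}, and in the uniformly elliptic case one can use the results of Ishii and Lions \cite{IL}. A general hyperbolic polynomial has no such square root at its disposal: by Br\"and\'en \cite{Bra}, it may happen that none of its powers has a definite determinantal representation.

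We show that no further structure is needed. Hyperbolicity and smoothness of the coefficients imply the structure condition for every branch, and we determine exactly how much smoothness is required. This gives an elliptic counterpart of Bronshtein's solution of the Cauchy problem.

\subsection{Hyperbolic polynomials as differential operators}

Let $M$ be a smooth $n$-manifold and $J^2M$ the bundle of $2$-jets of real functions. In a chart, a jet is a triple $J=(r,p,X)\in\R\times\R^n\times\Sym(n)$. The set $\mathcal P_x$ of jets $(0,0,B)$ at $x$ with $B\ge0$ does not depend on the chart. Fix a smooth function $\psi<0$ on $M$ and put $e:=J^2\psi$.

\begin{definition}
A \emph{G\aa rding--Dirichlet operator} of degree $d$ is a function $g$ on $J^2M$ which is a homogeneous polynomial of degree $d$ on each fiber, such that
\[
g(x,Ze(x)-J)=\prod_{k=1}^d\big(Z-\la_k(x,J)\big)
\]
with real roots $\la_1\le\dots\le\la_d$, and $\la_1(x,B)\ge0$ for all $B\in\mathcal P_x$.
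\end{definition}

The last condition holds if and only if all $\la_k$ are nondecreasing in $X$; see Lemma \ref{l:Weyl}. For $d=1$ we get the linear operators $L$ with nonnegative characteristic form and $L\psi=1$. If $M$ is a ball in $\R^n$, $\psi=\frac12|x|^2-\text{const}$, and $g$ depends only on $x$ and $X$, we get the operators of \cite{HL}, now with variable coefficients.

Let $\Om\Subset M$ be open; its boundary may be empty. We write $|x-y|$ for the Euclidean distance in a fixed embedding $M\subseteq\R^N$. Put $\la=(\la_1,\dots,\la_d)$ and $\mathbf 1=(1,\dots,1)$. We consider the equations
\begin{equation}\label{eq:F}
F(x,J^2u):=\Phi\big(x,\la(x,J^2u+\chi(x))\big)=0\quad\text{in }\Om.
\end{equation}
Here $\chi$ is a continuous section of $J^2M$, and $\Phi:\ol\Om\times\R^d\to\R$ is nondecreasing in each of its last $d$ variables and satisfies
\begin{equation}\label{eq:Phi}
\Phi(x,\mu+t\mathbf 1)=\Phi(x,\mu)+t,\qquad|\Phi(x,\mu)-\Phi(y,\mu)|\le\omega(|x-y|)
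\end{equation}
for a modulus of continuity $\omega$. The choice $\Phi=\mu_k-f(x)$ gives the $k$-th branch $\la_k=f$. The Monge--Amp\`ere type equation $g=f$ is another instance; see Section \ref{s:app}. Solutions are understood in the viscosity sense.

We call $\Om$ \emph{strictly $g$-convex} if there is $\Psi\in C^2(M)$ with $\Psi\le0$ in $\Om$, $\Psi=0$ on $\p\Om$, and $\la_1(x,J^2\Psi)>0$ on $\ol\Om$. If $\p\Om=\emptyset$, we may take $\Psi=\psi$. For operators in $\R^n$ that depend only on $x$ and $X$, every smooth bounded uniformly convex domain qualifies.

\subsection{The main results}

\begin{theorem}\label{t:main}
Let $g$ be a G\aa rding--Dirichlet operator of degree $d$ whose coefficients are of class $C^{2d-1,1}$.
\begin{enumerate}
\item Let $u$ be upper and $v$ lower semicontinuous on $\ol\Om$. If $u$ is a subsolution and $v$ a supersolution of \eqref{eq:F}, and $u\le v$ on $\p\Om$, then $u\le v$ on $\ol\Om$.
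\item If $\Om$ is strictly $g$-convex, then for each $u_0\in C(\p\Om)$ there is a unique solution $u\in C(\ol\Om)$ of \eqref{eq:F} with $u=u_0$ on $\p\Om$.
\end{enumerate}
\end{theorem}

Thus there is a solution map $g\mapsto u$. It is H\"older continuous with respect to the uniform norms.

\begin{theorem}\label{t:Holder}
In the setting of Theorem \ref{t:main}(2), suppose that $u_0$ is the restriction of a function in $C^2(M)$, that $\chi$ is H\"older continuous, and that $\omega$ is a H\"older modulus. Then there are $\ga\in(0,1]$ and $C,\ep_0>0$ such that:
\begin{enumerate}
\item $u\in C^{0,\ga}(\ol\Om)$.
\item Let $\tilde g$ be a G\aa rding--Dirichlet operator of degree $d$, for the same $\psi$, with continuous coefficients and $\|g-\tilde g\|_{C^0(\ol\Om)}\le\ep_0$. If $\tilde u\in C(\ol\Om)$ solves the Dirichlet problem for $\tilde g$ with the same $\Phi,\chi,u_0$, then
\[
\|u-\tilde u\|_{C^0(\ol\Om)}\le C\,\|g-\tilde g\|_{C^0(\ol\Om)}^{\ga/(2d)}.
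\]
\end{enumerate}
\end{theorem}

Here the norm of $g-\tilde g$ is that of its coefficients, taken with respect to a fixed norm on $J^2M$.

Both theorems follow from a statement about roots of polynomials. Let $\GD(d)$ be the set of real polynomials $P(X,w;Z)$ on $\Sym(n)\times\R^\ell\times\R$ which are homogeneous of degree $d$, monic of degree $d$ in $Z$, have only real roots $\la_1(X,w)\le\dots\le\la_d(X,w)$, and satisfy $\la_1(B,0)\ge0$ for $B\ge0$. Our main technical result is the following.

\begin{theorem}\label{t:tech}
Let $U_0\Subset U_1\Subset U\subseteq\R^m$ be open, with $U_0$ convex. Let $x\mapsto P_x$ belong to $C^{2d-1,1}(U,\GD(d))$. There is a constant $C$ such that the following holds for $x,y\in U_0$, $w\in\R^\ell$, and $1\le k\le d$.
\begin{enumerate}
\item If $\la_k$ is a simple root at $(x,X,w)$, then
\begin{equation}\label{eq:inf}
|\nabla_x\la_k|\le C\Big(\tr\big(\nabla_X\la_k\cdot X^2\big)^{1/2}+|w|\Big).
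\end{equation}
\item If $\al>0$ and $X,Y\in\Sym(n)$ satisfy
\begin{equation}\label{eq:XY}
\langle X\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\le\al|\xi-\xi'|^2,\qquad\xi,\xi'\in\R^n,
\end{equation}
then, whatever the multiplicities,
\begin{equation}\label{eq:fin}
\la_k(x,X,w)-\la_k(y,Y,w)\le C\big(\al|x-y|^2+|w||x-y|\big).
\end{equation}
\end{enumerate}
The constant depends only on $d,n,\ell,m$, on $\operatorname{dist}(U_0,\p U_1)$, and on an upper bound for $\|P\|_{C^{2d-1,1}(\ol U_1)}$.
\end{theorem}

If $P$ does not depend on $X$, then \eqref{eq:fin} is the conclusion of Bronshtein's theorem. If $P=Z-\tr(a(x)X)$ with $a\ge0$, then \eqref{eq:inf} is Oleinik's inequality $|\tr(\p_ia\cdot X)|^2\le C\tr(aX^2)$; see \cite{OR}. In general, Bronshtein's theorem only bounds $|\nabla_x\la_k|$ by $C(\|X\|+|w|)$. For $\|X\|\approx\al$ this leads to the error $\al|x-y|$ in place of $\al|x-y|^2$, which is too large for the comparison principle.

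\subsection{Applications}

In Section \ref{s:app} we solve the Dirichlet problem for $g=f$ with continuous $f\ge0$. This includes the mixed complex Hessian equations
\[
(\chi+dd^cu)^d\wedge\theta_1\wedge\dots\wedge\theta_{\nu-d}=f\,dV\quad\text{in }\Om\subseteq\C^\nu,
\]
where the forms $\theta_j$ are semipositive and may change rank. We also obtain a Glaeser type inequality for families of stable polynomials.

\subsection{On the optimality of the results}

The elliptic problem needs twice as many derivatives as Bronshtein's theorem, in every degree.

\begin{theorem}\label{t:sharp}
For each $d\ge1$ there is a G\aa rding--Dirichlet operator of degree $d$ on an open subset of $\R^4$, with coefficients in $C^{2d-1,\ga}$ for all $\ga<1$, such that comparison fails for the equation $\la_1=0$ on a ball.
\end{theorem}

For $d=1$, examples with H\"older continuous square roots are known; see \cite{Bru}. Hyperbolicity cannot be omitted either, even if the coefficients are polynomials (Example \ref{e:nonhyp}).

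Finally, no lower bound for the exponent $\ga$ in Theorem \ref{t:Holder} holds. For $0<\ga<1$, the function $|x|^\ga$ solves $\ga^{-1}xu'-u=0$ on $(-1,1)$, and all assumptions are satisfied with $\psi=-1$ and $\Psi=x^2-1$.

\subsection{Structure of the paper}

Sections \ref{s:visc} and \ref{s:hyp} collect what we need about viscosity solutions and hyperbolic polynomials. Section \ref{s:wedge} contains an estimate for polynomials in two variables, from which Theorem \ref{t:tech} is derived in Section \ref{s:tech}. Theorems \ref{t:main} and \ref{t:Holder} are proved in Section \ref{s:main}. The applications follow in Section \ref{s:app} and the counterexamples in Section \ref{s:counter}.

\subsection{Notation}

We write $\Sym(n)$ for the real symmetric $n\times n$ matrices and $\|\cdot\|$ for the operator norm. The gradient $\nabla_X\la$ is the symmetric matrix for which $\tr(\nabla_X\la\cdot B)$ is the derivative of $\la$ in the direction $B$. Constants denoted by $C$ may differ from one occurrence to the next.

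\section{Viscosity solutions}\label{s:visc}

An upper semicontinuous function $u$ is a \emph{subsolution} of $F=0$ if $F(x,J^2\varphi)\ge0$ whenever a $C^2$ function $\varphi$ touches $u$ from above at $x\in\Om$. A lower semicontinuous function $v$ is a \emph{supersolution} if $F(x,J^2\varphi)\le0$ whenever $\varphi$ touches $v$ from below. A \emph{solution} is both.

Let $\ol J^{2,+}u(x)$ be the set of limits of jets of upper test functions at points $x_i$ with $x_i\to x$ and $u(x_i)\to u(x)$. Define $\ol J^{2,-}v(x)$ likewise. For continuous $F$, the above inequalities extend to these sets. Uniform limits of solutions are solutions. We use two further results.

\begin{theorem}[{Theorem on sums \cite[Theorem 3.2]{CIL}}]\label{t:sums}
Let $u$ be upper and $v$ lower semicontinuous on an open subset of $\R^n$, and let $\varphi$ be of class $C^2$. Suppose that $u(x)-v(y)-\varphi(x,y)$ has a local maximum at $(x,y)$, and put $A=D^2\varphi(x,y)$. For each $\ep>0$ there are $X,Y\in\Sym(n)$ with
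\begin{gather*}
(u(x),D_x\varphi,X)\in\ol J^{2,+}u(x),\qquad(v(y),-D_y\varphi,Y)\in\ol J^{2,-}v(y),\\
-(\ep^{-1}+\|A\|)I\le\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le A+\ep A^2.
\end{gather*}
\end{theorem}

\begin{theorem}[{Perron's method \cite[Theorem 4.1]{CIL}}]\label{t:Perron}
Let $F$ be continuous, nonincreasing in $r$, and nondecreasing in $X$, and assume that comparison holds on $\Om$. If there are a subsolution and a supersolution in $C(\ol\Om)$ with boundary values $u_0$, then there is a solution in $C(\ol\Om)$ with boundary values $u_0$.
\end{theorem}

Apart from the use of comparison, the proof of Theorem \ref{t:Perron} is local. So it is valid on manifolds.

\section{Hyperbolic polynomials}\label{s:hyp}

The facts in this section are classical. Let $P(v;Z)$ be a real homogeneous polynomial of degree $d$ in $(v,Z)$, monic of degree $d$ in $Z$, with real roots $\la_1(v)\le\dots\le\la_d(v)$ for all real $v$. The roots are continuous and positively homogeneous, and $\la_d(-v)=-\la_1(v)$. Moreover $|\la_k(v)|\le C|v|$, where $C$ is controlled by the coefficients.

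\begin{lemma}\label{l:strip}
For real $v,v'$, all roots of $P(v+iv';\cdot)$ lie in the strip $\la_1(v')\le\im Z\le\la_d(v')$.
\end{lemma}

\begin{proof}
By G\aa rding's theorem \cite{Ga}, $P$ is hyperbolic in every direction $(v',Z')$ with $Z'>\la_d(v')$. This means that its restriction to each real line with this direction has only real zeros. Hence $P(v+iv';Z)\ne0$ if $\im Z>\la_d(v')$. For the other bound, replace $(v,v',Z)$ by its negative.
\end{proof}

We remove multiple roots by the device of Nuij \cite{Nu}, which is also used in \cite{Wa,PR24}. Put
\begin{equation}\label{eq:Nuij}
P^\sharp(v,s;Z):=(1+s\,\p_Z)^{d-1}P(v;Z).
\end{equation}
This polynomial is homogeneous of degree $d$ in $(v,s,Z)$ and equals $P$ for $s=0$. Its roots are real for all real $s$ and simple for $s\ne0$.

\begin{lemma}\label{l:Weyl}
We have $\la_1(v')\le\la_k(v+v')-\la_k(v)\le\la_d(v')$.
\end{lemma}

\begin{proof}
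For $s\ne0$, the roots $\la_k^\sharp(v,s)$ of $P^\sharp$ are analytic. Apply Lemma \ref{l:strip} to $P^\sharp$ at $(v,s)+i\tau(v',0)$ and let $\tau\downarrow0$. This shows that the derivative of $\la_k^\sharp$ in the direction $(v',0)$ lies in $[\la_1(v'),\la_d(v')]$. Integrate and let $s\to0$.
\end{proof}

In particular, the roots are Lipschitz in $v$. If $P\in\GD(d)$, they are nondecreasing in $X$. In that case also $P^\sharp\in\GD(d)$, with $(w,s)$ in the role of $w$.

\section{Polynomials without zeros in a wedge}\label{s:wedge}

For a polynomial $Q(\ze)=\sum_kc_k\ze^k$ and $\eta>0$ we set $N_\eta(Q):=\max_k|c_k|\eta^k$.

\begin{lemma}\label{l:wedge}
For all integers $r,D\ge1$ and all $L\ge1$ there is a constant $C$ with the following property. Let $T(z,\ze)=\sum_{j=0}^rT_j(\ze)z^j$ be a complex polynomial with $\deg T_j\le D$ such that
\begin{enumerate}
\item[(a)] $T(z,\ze)\ne0$ whenever $z\in\R$, $|z|<\im\ze$, and $|\ze|<1$;
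\item[(b)] $N_1(T_j)\le L\,N_1(T_0)$ for all $j$.
\end{enumerate}
Then $N_\eta(T_j)\le(C/\eta)^jN_\eta(T_0)$ for all $j$ and all $0<\eta\le1$.
\end{lemma}

The proof is a quantitative version of the Puiseux series argument that goes back to Rellich \cite{Re}. Wakabayashi's proof of Bronshtein's theorem \cite{Wa} likewise studies the complex zeros of Taylor polynomials. What matters for us is that $D$ affects only the constant and is unrelated to $r$.

\begin{proof}
By (a), $T_0\ne0$. We may assume that $T\ne T_0$. Write $T=\sum c_{jk}z^j\ze^k$ and
\[
\kappa(\eta):=\eta\,\max_{1\le j\le r}\Big(\frac{N_\eta(T_j)}{N_\eta(T_0)}\Big)^{1/j}.
\]
We have to bound $\kappa$ on $(0,1]$. It is continuous, and $\kappa(1)\le L$ by (b).

A maximum of finitely many affine functions of $\log\eta$ is attained by each of them on an interval. Hence $(0,1]$ splits into at most $S:=r(D+1)^2$ intervals, on each of which there are indices $k_0$ and $(j_1,k_1)$, $j_1\ge1$, with
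\begin{equation}\label{eq:piece}
N_\eta(T_0)=|c_{0k_0}|\eta^{k_0},\qquad\kappa(\eta)=\Big|\frac{c_{j_1k_1}}{c_{0k_0}}\Big|^{1/j_1}\eta^{1-\sigma},\qquad\sigma:=\frac{k_0-k_1}{j_1}\le D.
\end{equation}

Suppose that the lemma is false. Then there is a sequence of polynomials $T$ satisfying (a) and (b) for which $\kappa$ takes a value $K$, with $K\to\infty$. We suppress the index of the sequence and assume $K^{1/2}>L$.

As $\eta$ decreases from $1$, there is an interval on which $\kappa\ge K^{1/2}$ and over which $\kappa$ passes from $K^{1/2}$ to $K$. It contains an interval $[\eta_-,\eta_+]$ on which \eqref{eq:piece} holds and $\kappa(\eta_-)\ge K^{1/(2S)}\kappa(\eta_+)$. Consequently,
\[
\sigma>1\qquad\text{and}\qquad R:=\eta_+/\eta_-\ge K^{1/(2SD)}\to\infty.
\]
After passing to a subsequence, $k_0,j_1,k_1$, and thus $\sigma$, are fixed.

For $\eta\in[\eta_-,\eta_+]$ put $s(\eta):=\eta/\kappa(\eta)$ and
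\[
m_{jk}(\eta):=\frac{|c_{jk}|\,s(\eta)^j\eta^k}{N_\eta(T_0)}.
\]
By the definition of $\kappa$ we have $m_{jk}\le1$, and $m_{0k_0}=m_{j_1k_1}=1$. By \eqref{eq:piece}, $m_{jk}$ is a constant multiple of $\eta^{\sigma j+k-k_0}$. If this exponent is nonzero, its modulus is at least $1/r$. In that case $m_{jk}(\eta_*)\le R^{-1/(2r)}$ at $\eta_*:=(\eta_-\eta_+)^{1/2}$. Therefore, along a subsequence,
\begin{equation}\label{eq:limit}
\frac{T(s(\eta_*)z,\eta_*\ze)}{c_{0k_0}\eta_*^{k_0}}\longrightarrow T^\infty(z,\ze)=\sum_jb_jz^j\ze^{k_0-\sigma j}.
\end{equation}
The sum runs over those $j$ for which $k_0-\sigma j$ is a nonnegative integer, and $b_0=1$, $|b_{j_1}|=1$.

Fix $z\in\R$. We have $\eta_*\le R^{-1/2}\to0$ and $s(\eta_*)/\eta_*\le K^{-1/2}\to0$. So, by (a), the left-hand side of \eqref{eq:limit} eventually has no zeros in any given compact subset of $\{\im\ze>0\}$. The limit is monic in $\ze$. By Hurwitz's theorem,
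\[
T^\infty(z,\ze)\ne0\quad\text{for all }z\in\R\text{ and }\im\ze>0.
\]
On the other hand, the polynomial $\sum_jb_jt^j$ has a root $t_0\ne0$. Since $\sigma>1$, there is $\vartheta\in(0,\pi)$ such that $z:=t_0e^{i\sigma\vartheta}$ is real. Then $T^\infty(z,e^{i\vartheta})=e^{ik_0\vartheta}\sum_jb_jt_0^j=0$, a contradiction.
\end{proof}

\section{Proof of the main technical result}\label{s:tech}

In this section we prove Theorem \ref{t:tech}. All constants depend only on the quantities listed there.

\subsection{Strategy of the proof}

The curve $X(\ze)=X(I-\ze X)^{-1}$ starts at $X$ with velocity $X^2$. For real $\ze$ it is the usual tool for analyzing \eqref{eq:XY}; see \cite{IL,Bru}. We use it for complex $\ze$, where it has nonnegative imaginary part and is bounded \emph{independently of $X$}. Along this curve, $P$ is bounded below by $(\im\ze)^d$ and its derivatives in $x$ are bounded above by $C(\im\ze)^{-d}$. The quotient of these bounds accounts for the $2d$ derivatives, and Lemma \ref{l:wedge} then gives \eqref{eq:inf}. We integrate this inequality in Step 4.

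\subsection*{Step 1: Normalization}

Let $\la:=\la_k(x,X,w)$ be a simple root, so that $\la_k$ is $C^1$ near $(x,X,w)$. Put
\[
a:=\nabla_X\la_k,\qquad q:=\tr(aX^2).
\]
By Lemma \ref{l:Weyl}, $a\ge0$, $\tr a\le C$, and $|\nabla_w\la_k|\le C$.

Both sides of \eqref{eq:inf} are positively homogeneous of degree one in $(X,w)$. So it is enough to show that $|\nabla_x\la_k|\le C$ if $q\le1$ and $|w|\le1$. No bound for $X$ is available. However, Euler's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Euler}
|\la|=|\tr(aX)+\nabla_w\la_k\cdot w|\le(\tr a)^{1/2}q^{1/2}+C|w|\le C.
\end{equation}

\subsection*{Step 2: A polynomial without zeros in a wedge}

Let $\im\ze>0$ and $|\ze|<1$. If $\mu$ is an eigenvalue of $X$, the corresponding eigenvalue $\mu/(1-\ze\mu)$ of $X(\ze)$ has nonnegative imaginary part. Its modulus is at most $1/\im\ze$, because $|1-\ze\mu|\ge|\mu|\im\ze$. As $X$ is diagonalized by a real orthogonal matrix,
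\begin{equation}\label{eq:Xz}
\im X(\ze)\ge0,\qquad\|X(\ze)\|\le1/\im\ze.
\end{equation}

Fix a unit vector $\nu\in\R^m$. For $|t|<t_1:=\operatorname{dist}(U_0,\p U_1)$ define
\[
f(t,\ze):=P_{x+t\nu}\big(X(\ze),w;\la-\ze\big).
\]
By \eqref{eq:Xz} and Lemma \ref{l:strip}, all roots of $P_{x+t\nu}(X(\ze),w;\cdot)$ lie in the closed upper half-plane. Their distance from $\la-\ze$ is thus at least $\im\ze$. By \eqref{eq:Euler} and \eqref{eq:Xz}, the arguments of $P_{x+t\nu}$ are bounded by $C/\im\ze$. Hence
\begin{equation}\label{eq:two}
|f(t,\ze)|\ge(\im\ze)^d,\qquad\|f(\cdot,\ze)\|_{C^{2d-1,1}}\le C(\im\ze)^{-d}.
\end{equation}

Let $\hat f(t,\ze)$ be the Taylor polynomial of $f$ in $t$ at $0$ of degree $2d-1$. By \eqref{eq:two}, there is a constant $c\in(0,t_1)$ such that, for real $t$ with $|t|<c\im\ze$,
\[
|f(t,\ze)-\hat f(t,\ze)|\le C|t|^{2d}(\im\ze)^{-d}<(\im\ze)^d\le|f(t,\ze)|.
\]
For these $t$ we thus have $\hat f(t,\ze)\ne0$. Set
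\[
T(z,\ze):=\det(I-\ze X)^d\,\hat f(cz,\ze)=\sum_{j=0}^{2d-1}T_j(\ze)z^j.
\]
The entries of $\det(I-\ze X)\cdot(X(\ze),w,\la-\ze)$ are polynomials in $\ze$ of degree at most $n+1$. Since $P$ and its derivatives in $x$ are homogeneous of degree $d$, each $T_j$ is a polynomial of degree at most $D:=(n+1)d$. The determinant has only real zeros, so $T$ satisfies condition (a) of Lemma \ref{l:wedge}.

On the disk $|\ze-i/2|\le1/4$ we have $|T_j|\le C|T_0|$, by \eqref{eq:two}. On the polynomials of degree at most $D$, the supremum over this disk is a norm equivalent to $N_1$. Thus (b) holds as well, with a constant $L$ that does not depend on $X$.

\subsection*{Step 3: Proof of \eqref{eq:inf}}

Lemma \ref{l:wedge} yields $|T_1(0)|\le C\eta^{-1}N_\eta(T_0)$ for $0<\eta\le1$. We have $T_0(0)=P_x(X,w;\la)=0$, so letting $\eta\to0$ gives
\[
|T_1(0)|\le C\,|T_0'(0)|.
\]
At the simple root, $\p_ZP\ne0$, $\nabla_XP=-\p_ZP\cdot a$, and $\nabla_xP=-\p_ZP\cdot\nabla_x\la_k$. Since $X(\ze)=X+\ze X^2+O(\ze^2)$, we find
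\[
T_0'(0)=-\p_ZP\cdot(q+1),\qquad T_1(0)=-c\,\p_ZP\cdot\langle\nabla_x\la_k,\nu\rangle.
\]
Therefore $|\langle\nabla_x\la_k,\nu\rangle|\le2C/c$. This proves \eqref{eq:inf}.

\subsection*{Step 4: Proof of \eqref{eq:fin}}

The coefficients of $P^\sharp$ in \eqref{eq:Nuij} are linear combinations of those of $P$. It suffices to prove \eqref{eq:fin} for $P^\sharp$ at $(w,s)$ with $s\ne0$, with a constant independent of $s$, and to let $s\to0$. So we may assume that, for the given $w$, the roots are simple for all $x$ and $X$.

Taking $\xi=0$ in \eqref{eq:XY} shows that $Y\ge-\al I$. Hence
\[
Y_t:=Y\Big(I+\frac t{2\al}Y\Big)^{-1},\qquad0\le t\le1,
\]
is well defined, with $Y_0=Y$ and $\dot Y_t=-Y_t^2/(2\al)$. For $\xi'=(I+Y/(2\al))^{-1}\xi$ we have $\xi-\xi'=Y\xi'/(2\al)$, and \eqref{eq:XY} gives
\[
\langle X\xi,\xi\rangle\le\langle Y\xi',\xi'\rangle+2\al|\xi-\xi'|^2=\langle Y_1\xi,\xi\rangle.
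\]
That is, $X\le Y_1$.

Let $h(t):=\la_k(y+t(x-y),Y_t,w)$ and $q_t:=\tr(\nabla_X\la_k\cdot Y_t^2)\ge0$. By \eqref{eq:inf},
\[
h'(t)\le C|x-y|\big(q_t^{1/2}+|w|\big)-\frac{q_t}{2\al}\le\frac{C^2}2\al|x-y|^2+C|w||x-y|.
\]
Since $h(0)=\la_k(y,Y,w)$ and $h(1)\ge\la_k(x,X,w)$, we obtain \eqref{eq:fin}. The proof of Theorem \ref{t:tech} is complete. \qed

\section{Proofs of the main results}\label{s:main}

With Theorem \ref{t:tech} at hand, we can use the doubling of variables as in \cite{CIL,IL}.

\subsection{Reduction to $\psi=-1$}

Substitute $u=|\psi|\hat u$. The map $J^2\hat u\mapsto J^2u$ is a smooth linear automorphism of $J^2M$. It sends $J^2(-1)$ to $e$ and each $\mathcal P_x$ onto itself. All assumptions and conclusions are preserved when $g,\chi,\Psi,u_0$ are transformed accordingly. So we assume from now on that $\psi=-1$. Then
\begin{equation}\label{eq:r}
\la_k(x,(r,p,X))=\la_k(x,(0,p,X))-r,\qquad F(x,(r,p,X))=F(x,(0,p,X))-r.
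\end{equation}

Cover $\ol\Om$ by finitely many coordinate balls, each relatively compact in a larger chart. Choose $\rho_0\in(0,1]$ such that any two points of $\ol\Om$ with $|x-y|\le\rho_0$ lie in a common ball. In these balls, the coordinate distance is comparable to $|x-y|$. We enlarge $\omega$ so that $\omega(\rho)\ge\rho$ and $\omega$ is also a modulus of continuity for $\chi$ in these charts.

\subsection{Doubling the variables}

\begin{lemma}\label{l:double}
There is $C_0\ge1$ with the following property. Let $u$ be upper and $v$ lower semicontinuous, and let $\al>0$. Suppose that $u(x)-v(y)-\al|x-y|^2$ has a local maximum at $(x,y)\in\Om\times\Om$ with $\rho:=|x-y|\le\rho_0$. Then there are $J\in\ol J^{2,+}u(x)$ and $J'\in\ol J^{2,-}v(y)$, whose first and second order parts are bounded by $C_0\al$, such that
\begin{equation}\label{eq:double}
u(x)-v(y)\le F(y,J')-F(x,J)+C_0\big(\al\rho^2+\omega(\rho)\big).
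\end{equation}
\end{lemma}

\begin{proof}
We work in a coordinate ball that contains $x$ and $y$. Let $\varphi$ be the function $\al|x-y|^2$ in these coordinates, and put $p=D_x\varphi$, $p'=-D_y\varphi$, $A=D^2\varphi$.

The smooth function $\varphi/\al$ vanishes to second order on the diagonal. So do its iterated derivatives in the directions $(\xi,\xi)$. Hence
\begin{gather*}
|p|+|p'|\le C\al\rho,\qquad|p-p'|\le C\al\rho^2,\qquad\|A\|\le C\al,\\
|A(\xi,\xi)|\le C\al\rho|\xi|,\qquad|\langle A(\xi,\xi),(\xi,\xi)\rangle|\le C\al\rho^2|\xi|^2.
\end{gather*}
Apply Theorem \ref{t:sums} with $\ep=1/\al$ and write $(\xi,\xi')=(\xi,\xi)+(0,\xi'-\xi)$. We obtain $J=(u(x),p,X)$ and $J'=(v(y),p',Y)$ with $\|X\|+\|Y\|\le C\al$ and
\[
\langle X\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\le C_1\al\big(\rho^2|\xi|^2+|\xi-\xi'|^2\big).
\]
Thus $X-C_1\al\rho^2I$ and $Y$ satisfy \eqref{eq:XY}, with $C_1\al$ in place of $\al$.

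We use Theorem \ref{t:tech} for
\[
P_x(X,w;Z):=g\big(x,Ze-(0,0,X)-w\big),\qquad w\in\R\times\R^n\times\Sym(n),
\]
at $w=(0,p,0)+\chi(x)$. Here $|w|\le C(\al\rho+1)$, so the right-hand side of \eqref{eq:fin} is at most $C(\al\rho^2+\rho)$. By Lemma \ref{l:Weyl}, we make an error of at most $C(\al\rho^2+\omega(\rho))$ if we replace $X-C_1\al\rho^2I$ by $X$ in the first root, and $w$ by $(0,p',0)+\chi(y)$ in the second. Together with \eqref{eq:r}, this gives for all $k$
\[
\la_k(x,J+\chi(x))\le\la_k(y,J'+\chi(y))+v(y)-u(x)+C\big(\al\rho^2+\omega(\rho)\big).
\]
Now \eqref{eq:double} follows from \eqref{eq:Phi} and the monotonicity of $\Phi$.
\end{proof}

If $u$ is a subsolution and $v$ a supersolution, then $F(y,J')-F(x,J)\le0$.

\subsection{Proof of Theorem \ref{t:main}}

(1) Suppose that $\delta:=\max_{\ol\Om}(u-v)>0$. Let $(x_\al,y_\al)$ maximize $u(x)-v(y)-\al|x-y|^2$ over $\ol\Om\times\ol\Om$. As $\al\to\infty$, we have $\al|x_\al-y_\al|^2\to0$, and all limit points of $x_\al$ and $y_\al$ maximize $u-v$ \cite[Lemma 3.1]{CIL}. So both points lie in $\Om$ for large $\al$. Lemma \ref{l:double} gives $\delta\le u(x_\al)-v(y_\al)\le o(1)$, a contradiction.

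(2) Uniqueness follows from (1). For existence, suppose first that $u_0\in C^2(M)$, and put
\[
\ul u:=u_0+b\Psi,\qquad\ol u:=u_0-b\Psi.
\]
By Lemma \ref{l:Weyl}, for $b>0$ and all $k$,
\[
\la_k(x,J^2\ul u+\chi)\ge b\la_1(x,J^2\Psi)-C,\qquad\la_k(x,J^2\ol u+\chi)\le C-b\la_1(x,J^2\Psi).
\]
For large $b$ we therefore have
\begin{equation}\label{eq:barrier}
F(x,J^2\ul u)\ge1,\qquad F(x,J^2\ol u)\le-1\qquad\text{on }\ol\Om.
\end{equation}
Theorem \ref{t:Perron} provides a solution $u$, and $\ul u\le u\le\ol u$ by (1).

If $u_0$ is only continuous, approximate it uniformly on $\p\Om$ by smooth functions. By \eqref{eq:r}, adding a positive constant preserves supersolutions. So (1) shows that two solutions differ by at most the largest difference of their boundary values. Hence the approximate solutions converge uniformly, and the limit solves the problem. \qed

\subsection{Proof of Theorem \ref{t:Holder}}

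We may assume that $\omega(\rho)\le C\rho^\beta$ for $\rho\le1$, where $0<\beta\le1$. Set $\ga:=\min\{\beta,1/C_0\}$. The barriers $\ul u,\ol u$ are Lipschitz on $\ol\Om$ and agree on $\p\Om$. So, if two functions $u_1,u_2$ lie between them, then
\begin{equation}\label{eq:bdry}
|u_1(x)-u_2(y)|\le C|x-y|\quad\text{whenever }x\in\p\Om\text{ or }y\in\p\Om.
\end{equation}

(1) Suppose that $u(x)-u(y)-K|x-y|^\ga$ has a positive maximum, attained at $(x,y)$. Then $\rho:=|x-y|>0$. If $K$ is large, then $\rho\le\rho_0$, and $x,y\in\Om$ by \eqref{eq:bdry}. The concave function $s\mapsto Ks^{\ga/2}$ lies below its tangent at $s=\rho^2$. Hence $(x,y)$ also maximizes $u(x)-u(y)-\al|x-y|^2$ for $\al=\frac\ga2K\rho^{\ga-2}$. By Lemma \ref{l:double},
\[
K\rho^\ga<u(x)-u(y)\le\tfrac12K\rho^\ga+C\rho^\ga.
\]
This is impossible for large $K$. Thus $|u(x)-u(y)|\le K|x-y|^\ga$ for some $K$.

(2) Put $\ep:=\|g-\tilde g\|_{C^0(\ol\Om)}$; we may assume that $0<\ep\le1$. On bounded sets of hyperbolic polynomials of degree $d$, the ordered roots are $1/d$-H\"older functions of the coefficients. By homogeneity, the operator $\tilde F$ associated with $\tilde g$ satisfies
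\begin{equation}\label{eq:FF}
|F(x,J)-\tilde F(x,J)|\le C\ep^{1/d}(1+|J|).
\end{equation}

For small $\ep$, \eqref{eq:barrier} gives $\tilde F(x,J^2\ul u)>0>\tilde F(x,J^2\ol u)$. If $\ul u-\tilde u$ had a positive maximum $c$, then $\ul u-c$ would touch $\tilde u$ from below at an interior point. There we would have $0\ge\tilde F(x,J^2\ul u)+c>0$. So $\ul u\le\tilde u$, and similarly $\tilde u\le\ol u$.

Let $\al:=\ep^{-(2-\ga)/(2d)}\ge1$, and let $(x,y)$ maximize $u(x)-\tilde u(y)-\al|x-y|^2$. Put $\rho:=|x-y|$. Comparing with the value at $(y,y)$, we get
\[
\al\rho^2\le u(x)-u(y)\le K\rho^\ga,\qquad\text{so that}\qquad\rho\le C\ep^{1/(2d)}.
\]
In particular, $\rho\le\rho_0$ for small $\ep$.

If $x$ or $y$ lies on $\p\Om$, then $u(x)-\tilde u(y)\le C\rho$ by \eqref{eq:bdry}. Otherwise we apply Lemma \ref{l:double}, for the operator $F$, to $u$ and $\tilde u$. We have $F(x,J)\ge0\ge\tilde F(y,J')$ and $|J'|\le C\al$. Hence, by \eqref{eq:FF},
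\[
u(x)-\tilde u(y)\le C\big(\al\ep^{1/d}+\rho^\ga\big).
\]
In both cases $\max(u-\tilde u)\le u(x)-\tilde u(y)\le C\ep^{\ga/(2d)}$. The bound for $\tilde u-u$ follows in the same way from the maximum of $\tilde u(x)-u(y)-\al|x-y|^2$. \qed

\section{Applications}\label{s:app}

\subsection{Equations of Monge--Amp\`ere type}

Let $\Gamma_x:=\{J:\la_1(x,J)>0\}$ be the G\aa rding cone, and let $f\ge0$ be continuous on $\ol\Om$. Consider
\begin{equation}\label{eq:MA}
g(x,J^2u+\chi)=f(x),\qquad J^2u+\chi\in\ol\Gamma_x.
\end{equation}
As usual, $u$ is a subsolution if $J^2\varphi+\chi\in\ol\Gamma_x$ and $g\ge f$ for all upper test functions $\varphi$. It is a supersolution if $g\le f$ for those lower test functions for which $J^2\varphi+\chi\in\Gamma_x$.

\begin{corollary}\label{c:MA}
Theorem \ref{t:main} holds for \eqref{eq:MA}. If $f$ is H\"older continuous, so does Theorem \ref{t:Holder}.
\end{corollary}

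\begin{proof}
We have $g=\la_1\cdots\la_d$. Let $\Phi(x,\mu)$ be the unique $t\le\min_k\mu_k$ with $\prod_k(\mu_k-t)=f(x)$. Then \eqref{eq:F} and \eqref{eq:MA} have the same sub- and supersolutions. The function $\Phi$ is nondecreasing in $\mu$ and satisfies the identity in \eqref{eq:Phi}. Since the geometric mean is superadditive,
\[
|\Phi(x,\mu)-\Phi(y,\mu)|\le|f(x)^{1/d}-f(y)^{1/d}|.\qedhere
\]
\end{proof}

\subsection{Mixed complex Hessian equations}

\begin{corollary}
Let $\Om\Subset\C^\nu$ be a smooth strictly pseudoconvex domain and $1\le d\le\nu$. Let $\theta_1,\dots,\theta_{\nu-d}$ be semipositive $(1,1)$-forms of class $C^{2d-1,1}$ near $\ol\Om$. Assume that their wedge product $\Theta$ vanishes nowhere. Then, for every continuous real $(1,1)$-form $\chi$, every continuous $f\ge0$, and every $u_0\in C(\p\Om)$, the problem
\[
(\chi+dd^cu)^d\wedge\Theta=f\,dV,\qquad u|_{\p\Om}=u_0,
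\]
has a unique continuous viscosity solution in the sense of \eqref{eq:MA}.
\end{corollary}

\begin{proof}
Take $\psi=|z|^2-\text{const}$. The form $\Theta$ is positive and nonzero, so $(dd^c\psi)^d\wedge\Theta>0$. Put
\[
g(x,J^2u):=\frac{(dd^cu)^d\wedge\Theta}{(dd^c\psi)^d\wedge\Theta}.
\]
If the $\theta_j$ are positive definite, then $g$ is a polarization of the determinant, and it has real roots by \cite{Ga}. The semipositive case follows by passing to the limit. For $B\in\mathcal P_x$, the polynomial $t\mapsto g(x,te+B)$ is monic with nonnegative coefficients, whence $\la_1(x,B)\ge0$. A strictly plurisubharmonic defining function of $\Om$ serves as $\Psi$. Now apply Corollary \ref{c:MA}.
\end{proof}

\subsection{Stable polynomials}

A real polynomial $Q(t_1,\dots,t_n)$ is \emph{stable} if it has no zeros with $\im t_i>0$ for all $i$.

\begin{corollary}
Let $x\mapsto Q_x$ be a $C^{2d-1,1}$ family of homogeneous stable polynomials of degree $d$ with $Q_x(1,\dots,1)=1$. Then, locally uniformly in $x$, at all real zeros $t$ of $Q_x$,
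\[
|\nabla_xQ|^2\le C\Big(\sum_i\p_{t_i}Q\Big)\Big(\sum_it_i^2\,\p_{t_i}Q\Big).
\]
\end{corollary}

\begin{proof}
The polynomial $Q_x(Z-X_{11},\dots,Z-X_{nn})$ belongs to $\GD(d)$, and $0$ is one of its roots at $X=\operatorname{diag}(t)$. If this root is simple, the assertion is \eqref{eq:inf}. Otherwise $\sum_i\p_{t_i}Q=0$, and two factors of $Q_x(t)=\prod_k\la_k$ vanish at $x$. The factors are Lipschitz in $x$ by Bronshtein's theorem, so $\nabla_xQ=0$.
\end{proof}

\section{Counterexamples}\label{s:counter}

We use coordinates $(t,y)\in\R\times\R^3$ on $M=\{t<1\}$ and take $\psi=t-1$. Let $\Om$ be the ball of radius $T<1$ about the origin. Put $E:=\{t\ge0,\ y=0\}$ and
\[
v:=0\text{ on }E,\qquad v:=1\text{ elsewhere}.
\]
Then $v$ is lower semicontinuous. It is a supersolution of $\p_tv+b\,\Delta_yv=0$ for every $b\ge0$ that vanishes on $E$. Indeed, $v$ is locally constant off $E$, and at points of $E$ every lower test function satisfies $\p_t\varphi\le0$. Therefore comparison fails if there is a subsolution $u$ with
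\begin{equation}\label{eq:fail}
u\le1\text{ on }\ol\Om,\qquad u(T,0)=0,\qquad u(0,0)>0.
\end{equation}

\subsection{Proof of Theorem \ref{t:sharp}}

For small $s_0>0$ and $0\le s\le s_0$, the polynomial
\[
Z(Z-1)\cdots(Z-d+1)+(-1)^ds
\]
has real roots $\beta_1(s)<\dots<\beta_d(s)$. Since $\beta_1(0)=0$ and $\beta_1'(0)=1/(d-1)!$, we may assume that $\beta_1(s)>0$ for $0<s\le s_0$. Choose a smooth function $\vartheta:\R^3\to[0,s_0]$ with $\vartheta(0)=0$ and $\vartheta(y)=s_0$ for $|y|\ge1$. For $t>0$ set
\[
h(t):=e^{-1/t},\qquad b_j(t,y):=t^{-10}h^2\,\beta_j\big(\vartheta(y/h)\big),
\]
and set $b_j:=0$ for $t\le0$.

Let $L_j:=\p_t+b_j\Delta_y$ and $g(J^2u):=\prod_{j=1}^dL_ju$. Since $L_j\psi=1$ and $b_j\ge0$, this is a G\aa rding--Dirichlet operator, and $\la_1=\min_jL_ju$. As $b_1=0$ on $E$, the function $v$ is a supersolution of $\la_1=0$.

\emph{Regularity of the coefficients.} The coefficients of $g$ are given by the elementary symmetric functions of the $b_j$. The first $d-1$ of these are constant multiples of powers of $t^{-10}h^2$, hence smooth. The last one is $t^{-10d}h^{2d}\vartheta(y/h)$. Its derivatives of order $i\le2d$ are $O(t^{-N}h^{2d-i})$, for some $N$. So it is of class $C^{2d-1}$.

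Let $G$ be one of its derivatives of order $2d-1$. Consider two points at distance $\rho$, with first coordinates $t'\le t$ and $t>0$. If $t'\ge t/2$, the values of $G$ differ by at most
\[
Ct^{-N}\min\{h(t),\rho\}\le Ct^{-N}h(t)^{1-\ga}\rho^\ga\le C_\ga\,\rho^\ga.
\]
If $t'<t/2$, both values are $O(t)=O(\rho)$. Thus the coefficients are in $C^{2d-1,\ga}$ for all $\ga<1$.

\emph{The subsolution.} For $t>0$ put $R:=|y|/h(t)$. With a constant $K>0$ to be chosen, define
\[
u:=\begin{cases}\max\{0,1-R^{-1/2}\}-K(T-t)&\text{if }t>0,\\1-K(T-t)&\text{if }t\le0,\end{cases}
\]
where the maximum is $0$ for $y=0$. This function is upper semicontinuous, and it is continuous except at the origin. We check that $L_j\varphi\ge0$ for all $j$ and all upper test functions $\varphi$.

Where $t>0$ and $R>1$, the function $u$ is smooth and $b_j\ge c\,t^{-10}h^2$ with $c:=\beta_1(s_0)>0$. There we have $\p_tu=K-\frac12t^{-2}R^{-1/2}$ and $\Delta_yu=\frac14h^{-2}R^{-5/2}$. Writing $\tau:=t^{-2}R^{-1/2}$, we get
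\[
L_ju\ge K-\tfrac12\tau+\tfrac c4\tau^5.
\]
We fix $K$ so large that the right-hand side is nonnegative for all $\tau\ge0$.

Where $t>0$ and $R\le1$, an upper test function for $u$ is also one for $-K(T-t)$, so $L_j\varphi\ge K$. Near any point with $t\le0$ other than the origin, $u$ is smooth, and at that point $b_j=0$ and $\p_tu=K$.

At the origin $b_j=0$ as well. Along a curve with $|y|=h(t)^{1/2}$ and $t\downarrow0$ we have $u=u(0,0)+Kt+o(t)$ and $|y|=o(t)$. Hence $\p_t\varphi\ge K$.

So $u$ is a subsolution of $\la_1=0$. It satisfies \eqref{eq:fail} if $T<1/K$. \qed

\subsection{Hyperbolicity is needed}

\begin{example}\label{e:nonhyp}
The equation
\[
(\p_tu)^3+|y|^2(\Delta_yu)^3=0
\]
has polynomial coefficients and is degenerate elliptic, but its polynomial is not hyperbolic. It is equivalent to $\p_tu+|y|^{2/3}\Delta_yu=0$, so $v$ is a supersolution. The function $u=T-t+\frac9{28}|y|^{4/3}$ solves the equation for $y\ne0$ and has no upper test functions at $y=0$. Thus it is a subsolution. For small $T$ it satisfies \eqref{eq:fail}, and comparison fails.
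\end{example}

\begin{thebibliography}{99}

\bibitem{Bra} P. Br\"and\'en, \emph{Obstructions to determinantal representability}, Adv. Math. \textbf{226} (2011), 1202--1212.

\bibitem{Br79} M. D. Bronshtein, \emph{Smoothness of roots of polynomials depending on parameters}, Sibirsk. Mat. Zh. \textbf{20} (1979), 493--501.

\bibitem{Br80} M. D. Bronshtein, \emph{The Cauchy problem for hyperbolic operators with characteristics of variable multiplicity}, Trudy Moskov. Mat. Obshch. \textbf{41} (1980), 83--99.

\bibitem{Bru} K. K. Brustad, \emph{On the comparison principle for second order elliptic equations without first and zeroth order terms}, arXiv:2008.08399.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CHLP} M. Cirant, F. R. Harvey, H. B. Lawson, and K. R. Payne, \emph{Comparison principles for general potential theories and PDEs}, Ann. of Math. Stud. 218, Princeton University Press, 2023.

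\bibitem{CP} M. Cirant and K. R. Payne, \emph{On viscosity solutions to the Dirichlet problem for elliptic branches of inhomogeneous fully nonlinear equations}, Publ. Mat. \textbf{61} (2017), 529--575.

\bibitem{CPR} M. Cirant, K. R. Payne, and D. F. Redaelli, \emph{Comparison principles for nonlinear potential theories and PDEs with fiberegularity and sufficient monotonicity}, arXiv:2303.16735.

\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{Fr} M. I. Freidlin, \emph{On the factorization of non-negative definite matrices}, Theory Probab. Appl. \textbf{13} (1968), 354--356.

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem{HL09} F. R. Harvey and H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. \textbf{62} (2009), 396--443.

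\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{Hyperbolic polynomials and the Dirichlet problem}, arXiv:0912.5220.

\bibitem{HL11} F. R. Harvey and H. B. Lawson, \emph{Dirichlet duality and the nonlinear Dirichlet problem on Riemannian manifolds}, J. Differential Geom. \textbf{88} (2011), 395--482.

\bibitem{HL19} F. R. Harvey and H. B. Lawson, \emph{The inhomogeneous Dirichlet problem for natural operators on manifolds}, Ann. Inst. Fourier \textbf{69} (2019), 3017--3064.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{Kr} N. V. Krylov, \emph{On the general notion of fully nonlinear second-order elliptic equations}, Trans. Amer. Math. Soc. \textbf{347} (1995), 857--895.

\bibitem{Nu} W. Nuij, \emph{A note on hyperbolic polynomials}, Math. Scand. \textbf{23} (1968), 69--72.

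\bibitem{OR} O. A. Oleinik and E. V. Radkevich, \emph{Second order equations with nonnegative characteristic form}, Plenum Press, 1973.

\bibitem{PR15} A. Parusi\'nski and A. Rainer, \emph{A new proof of Bronshtein's theorem}, J. Hyperbolic Differ. Equ. \textbf{12} (2015), 671--688.

\bibitem{PR24} A. Parusi\'nski and A. Rainer, \emph{Continuity of the solution map for hyperbolic polynomials}, arXiv:2410.01321.

\bibitem{PS} R. S. Phillips and L. Sarason, \emph{Elliptic-parabolic equations of the second order}, J. Math. Mech. \textbf{17} (1968), 891--917.

\bibitem{Re} F. Rellich, \emph{St\"orungstheorie der Spektralzerlegung, I}, Math. Ann. \textbf{113} (1937), 600--619.

\bibitem{Wa} S. Wakabayashi, \emph{Remarks on hyperbolic polynomials}, Tsukuba J. Math. \textbf{10} (1986), 17--28.

\end{thebibliography}

\end{document}
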